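\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NC}{\mathsf{NC}^1}
\newcommand{\ALT}{\mathsf{ALOGTIME}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{notations}[subsubsection]{Notations}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\title[The word problem of a free group is in $\NC$]
{The word problem of a free group is in $\NC$}
\author{Claude}
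\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}\setcounter{tocdepth}{2}

\begin{abstract}
The word problem of a non-abelian free group is solvable in logarithmic
space by Lipton and Zalcstein, and is hard for $\NC$ by Robinson. We prove
that it lies in uniform $\NC$, and hence is complete for this class. The
same upper bound holds for every finitely generated linear group in
positive characteristic. More generally, we show that for a fixed prime
$p$, arithmetic formulas of logarithmic depth over $\F_p[t_1,\dots,t_r]$
can be evaluated by Boolean circuits of logarithmic depth. The proof
represents the elements of a large finite field by functions on an
Artin--Schreier cover of the affine plane. Using the Cartier operator, we
show that addition and multiplication have constant depth in this
representation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

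The parallel complexity of word problems has been closely tied to the
class $\NC$ since the work of Barrington \cite{Bar}. Let $G$ be a group
with a fixed finite generating set. Its word problem is to decide whether
a word of length $n$ in the generators and their inverses represents the
identity. A language is in $\NC$ if it is recognized by Boolean circuits of
fan-in two and depth $O(\log n)$. The uniform version of this class is
alternating logarithmic time, denoted by $\ALT$. Barrington proved that the
word problem of a finite non-solvable group is complete for $\NC$.

The most basic infinite non-solvable group is the free group of rank two,
whose word problem is also called the two-sided Dyck language. Lipton and
Zalcstein \cite{LZ} showed that it is in logarithmic space. Their theorem
covers all finitely generated linear groups in characteristic zero, and
Simon \cite{Sim} treated positive characteristic. Robinson \cite{Rob}
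proved that the word problem of the free group is hard for $\NC$.
Bartholdi, Figelius, Lohrey and Wei{\ss} \cite{BFLW} extended this lower
bound to many other groups, and pointed out that no completeness result was
known for the free group. Several other problems have been classified
only up to reduction to this one, see for example \cite{LSW}.

The best upper bound on the depth that we know of comes from arithmetic
circuits. A word in a linear group is a product of matrices of fixed size,
so its entries are given by arithmetic formulas of depth $O(\log n)$. Such
formulas were studied in \cite{BCGR} and \cite{CMTV}. Over a fixed finite
ring they can be evaluated in $\NC$. Over $\Z$ or $\F_p[t]$ the
intermediate values are long, and one multiplication already has unbounded
depth in the usual representation. Jung \cite{Jung} obtained Boolean depth
$O(\log n\log^*n)$ by using the Chinese remainder theorem recursively. The
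question whether the factor $\log^*n$ can be removed is discussed in
\cite{All}.

We remove this factor in positive characteristic. As free groups are
linear in positive characteristic, this determines the complexity of their
word problem. Throughout, $p$ is a fixed prime, and implied constants may
depend on it. We prove the following.

1) (Theorem \ref{localmult}) Every finite field of characteristic $p$ has a
redundant representation, of length polynomial in its cardinality, in which
each symbol of a sum or a product depends on a bounded number of symbols of
the operands. The bound depends only on $p$. The result is in the same
representation as the operands, so the operations can be iterated.

2) (Theorem \ref{main}) The coefficients of the value of a uniform formula
of depth $O(\log n)$ over $\F_p[t_1,\dots,t_r]$ can be computed in $\ALT$.
This applies to products of $n$ matrices of fixed size over $\F_p[t]$
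(Corollary \ref{matrices}).

3) (Theorem \ref{linear}) The word problem of a finitely generated linear
group in characteristic $p$ is in $\ALT$. It is $\ALT$-complete if the
group is not solvable.

4) (Corollaries \ref{free} and \ref{special}) The word problem of a
finitely generated non-abelian free group is $\ALT$-complete. The word
problems of right-angled Artin groups, Coxeter groups and fundamental
groups of closed hyperbolic $3$-manifolds are in $\ALT$.

Here is the idea of 1). An element of a field $F$ is represented as the
value, at one $F$-point of a surface, of a function with small pole order.
The function is stored as the table of its values at the points over a
fixed small field. Multiplying tables doubles the pole order. A Cartier
operator brings the pole order down again, and changes the value at the
$F$-point only by a power of Frobenius. This operator is built from
derivatives, and on our surface a derivative at a rational point can be
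read off from the values on one line through that point.

Several ingredients are borrowed. Multiplying in a large field by
evaluating functions at rational points is due to D. and G. Chudnovsky
\cite{CC}. The fact that Cartier operators \cite{Car} contract degrees
underlies Christol's theorem \cite{Chr}, and our operator is modeled on the
compatible Frobenius splittings of Mehta and Ramanathan \cite{MR}. Our
covers are \'etale because Frobenius has zero differential, as in Lang's
theorem \cite{Lang}. Like the towers of Garcia and Stichtenoth \cite{GS},
they combine complete splitting with bounded wild ramification, which we
measure by splitting over small discs as in \cite{AS}. The tables lie in a
Tanner code \cite{Tan} with Reed--Solomon local codes. Such codes with a
multiplication property were studied by Dinur, Liu and Zhang \cite{DLZ}.
Finally, we use two rounds of Jung's recursion to obtain uniformity.

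Our method needs a Frobenius. It does not treat formulas over $\Z$, or
general linear groups in characteristic zero such as $\mathrm{SL}_3(\Z)$.
The constants are very large, and we have not tried to optimize them.

\section{Alternating machines and formulas}

\subsection{Alternating logarithmic time}

We recall the standard facts needed for uniformity. They are not used in
Section 2. An alternating Turing machine \cite{CKS} has random access to
its input $w$, whose length is denoted by $n$. The class $\ALT$ consists of
the languages accepted by such machines in time $O(\log n)$. It coincides
with $\mathsf{DLOGTIME}$-uniform $\NC$, see \cite{Ruz} and \cite{BIS}.
We may assume that $n$ is large.

\begin{definition}
A string is \emph{short} if it has length $O(\log n)$. Let $f(w,\alpha)$ be
a function of the input and of a short string, with short values. We call
$f$ \emph{easy} if an alternating machine, with $\alpha$ and $\gamma$ on
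its work tapes, decides in time $O(\log n)$ whether $f(w,\alpha)=\gamma$.
A predicate is easy if its characteristic function is easy. By
\emph{small space} we mean deterministic work space $(\log\log n)^{O(1)}$,
with a read-only input tape and a write-only output tape.
\end{definition}

\begin{lemma}\label{easy}
\

1) The length of $w$ and its $i$-th symbol are easy functions.

2) Easy functions are closed under composition and under definition by
easy cases. Easy predicates are closed under Boolean operations and under
quantification over short strings.

3) A function from short strings to short strings which is computable in
small space is easy.
\end{lemma}
\begin{proof}
Statement 1) is immediate from random access. For 2), guess the
intermediate values and verify them on separate universal branches.
Quantifiers are implemented by alternation, and negation by exchanging
existential and universal states.

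Statement 3) is the simulation of space by alternating time from
\cite{CKS}. The relation $f(\alpha)=\gamma$ is decided by a deterministic
machine whose configurations have $s=(\log\log n)^{O(1)}$ bits. Guess the
middle configuration of its run and universally choose one half. After
$O(s)$ such rounds, which take time $s^{O(1)}=o(\log n)$, a single
transition remains. It is checked by one pass over $\alpha$ and $\gamma$.
\end{proof}

Polynomials over $\F_p$ of degree $O(\log n)$ are short strings, and they
can be added and multiplied in small space. By 2), the lexicographically
first monic irreducible polynomial $m$ of a given degree $O(\log n)$ is
therefore easy, and so is inversion in $\F_p[t]/(m)$.

\subsection{Uniform formulas}

\begin{definition}
A \emph{formula} of height $h$ over a commutative ring assigns a label
$\lambda(\alpha)$ to each binary string $\alpha$ of length at most $h$.
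A label is $+$, $\times$, or an element of the ring, called a constant.
Strings of length $h$ are labeled by constants. We put
$\val(\alpha)=\lambda(\alpha)$ if the label is a constant. Otherwise
$\val(\alpha)$ is obtained by applying the label to $\val(\alpha0)$ and
$\val(\alpha1)$. The \emph{value} of the formula is $\val(\emptyset)$.
\end{definition}

We call $\alpha$ an address. Labels below a constant play no role, and we
will not specify them.

\begin{definition}
A \emph{uniform formula} is a family of formulas $\Phi_w$ of height
$h=O(\log n)$, such that $h$ and the label at $\alpha$ are easy functions.
We use this notion in two cases.

a) The ring is $\F_p[t_1,\dots,t_r]$ with $r$ fixed, and the constants lie
in $\F_p\cup\{t_1,\dots,t_r\}$.

b) The ring is a field $\F_p[t]/(m)$, where $m$ has degree $O(\log n)$ and
is an easy function of $w$. Constants are written as polynomials of degree
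less than $\deg m$.

We allow the whole family to depend on further short strings, which are
treated as extra arguments of these functions.
\end{definition}

\begin{lemma}\label{fixedfield}
The value of a uniform formula over a fixed finite field is easy.
\end{lemma}
\begin{proof}
The machine keeps an address and a claimed value for it, starting at the
root. It guesses the label, and branches universally. One branch verifies
the label in time $O(\log n)$ and halts. On the other branch, if the label
is a constant, the machine compares it with the claim. Otherwise it guesses
values for the two children which are consistent with the claim, and moves
universally to one of them. Each move costs $O(1)$ steps.
\end{proof}

\section{Artin--Schreier surfaces and local multiplication}

\subsection{Construction of the surface}

\begin{notations}\label{notations}
We put
\[
Q=p^7,\qquad q=Q^2,\qquad c=3Q+2,\qquad \beta=2(p-1)(2p+c).
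\]
As $2p+c\le4Q$ and $40<p^6$, we have
\[
5\beta\le 40(p-1)Q<q.
\]
Let $\kappa=\F_q$ and $\wp(T)=T^q-T$. We fix
$\xi\in\F_{q^2}\setminus\kappa$, so that $\wp(\xi)\ne0$. For a vector or a
matrix $Z$, we write $Z^{(e)}$ for its entrywise $e$-th power.

In this section $F$ is a finite field containing $\F_{q^2}=\F_{p^{28}}$, and
$b$ is a column vector whose entries $b_1,\dots,b_k$ form a $\kappa$-basis
of $F$. The numbers $Q,q,c,\beta$ do not depend on $F$.
\end{notations}

\begin{construction}\label{surface}
The entries of $b^{(Q)}$ also form a $\kappa$-basis of $F$. So there is a
unique $k\times k$ matrix $M$ over $\kappa$ such that
\begin{equation}\label{defM}
b^{(q)}-b=\wp(\xi)\,M\,b^{(Q)}.
\end{equation}
Let $S=\kappa[x,y]$, and let $u,v$ be column vectors of $k$ variables each.
We define $A$ to be the quotient of $S[u,v]$ by the $2k$ relations
\begin{equation}\label{relations}
u^{(q)}-u=\wp(x)\,M\,v^{(Q)},\qquad v^{(q)}-v=\wp(y)\,M\,u^{(Q)}.
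\end{equation}
By \eqref{defM}, there is a homomorphism of $\kappa$-algebras
\[
\varphi:A\to F,\qquad x,y\mapsto\xi,\qquad u,v\mapsto b.
\]
For $a=\sum a_ib_i\in F$ with $a_i\in\kappa$, we put $\ell_a=\sum a_iu_i$.
Then $\varphi(\ell_a)=a$.

Every element of $\kappa^{2k+2}$ satisfies \eqref{relations}. So the set of
$\kappa$-points of $\Spec A$ is $\Sigma=\kappa^{2k+2}$, of cardinality
$q^2|F|^2$. We call elements of $\kappa^\Sigma$ \emph{tables}, and write
$\ev:A\to\kappa^\Sigma$ for the evaluation homomorphism.
\end{construction}

\begin{lemma}\label{basic}
\

1) The $S$-algebra $A$ is finite \'etale of rank $N=q^{2k}$. Every connected
component of $\Spec A$ contains a point of $\Sigma$.

2) There is an $S$-algebra automorphism $\theta$ of $A$ such that
$\varphi(\theta f)=\varphi(f)^{q^2}$ for all $f\in A$.
\end{lemma}
\begin{proof}
The relations express $u_i^q$ and $v_i^q$ by terms of degree at most $Q<q$
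in $u,v$. So $A$ is finite over $S$. Since $p$ divides $Q$, the Jacobian
matrix of the relations with respect to $u,v$ is minus the identity. So $A$
is \'etale. The fiber over $x=y=0$ consists of $q^{2k}$ rational points.
Each component is finite \'etale over $\Spec S$, hence surjects onto it, and
so meets this fiber. This proves 1).

Write $b^{(q^2)}=Gb$ with $G\in\mathrm{GL}_k(\kappa)$. We raise
\eqref{defM} to the power $q^2$. As $\xi^{q^2}=\xi$, we get
$G(b^{(q)}-b)=\wp(\xi)MG^{(Q)}b^{(Q)}$, and hence $GM=MG^{(Q)}$. The
substitution $u\mapsto Gu$, $v\mapsto Gv$ therefore multiplies each vector
of relations by $G$, and defines an automorphism $\theta$. The two
$\kappa$-algebra homomorphisms $\varphi\circ\theta$ and $\varphi^{q^2}$
agree on the generators. This proves 2).
\end{proof}

In particular $A$ is smooth over $\kappa$, and $dx,dy$ form a basis of
$\Omega_{A/\kappa}$. We denote by $\partial_x,\partial_y$ the dual
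derivations of $A$. They commute.

\subsection{Pole orders}

Give $\kappa(x,y)$ the non-archimedean absolute value with $|g|=2^{\deg g}$
for $g\in S$, where $\deg$ is the total degree. Let $K$ be a complete
algebraically closed valued extension of this field. By Lemma \ref{basic},
there are exactly $N$ homomorphisms of $S$-algebras $\iota:A\to K$, and they
identify $A\otimes_SK$ with $K^N$.

\begin{definition}
For a real number $d\geq0$, we put
\[
A_d=\{f\in A:\ |\iota(f)|\le2^d\text{ for all }\iota\}.
\]
\end{definition}

These are $\kappa$-subspaces of $A$ which are stable under $\theta$. We have
$x,y\in A_1$ and $A_dA_e\subseteq A_{d+e}$. If $f^p\in A_d$, then
$f\in A_{d/p}$.

\begin{lemma}\label{poles}
\

1) All $u_i$ and $v_i$ lie in $A_2$. In particular $\ell_a\in A_2$ for all
$a\in F$.

2) Let $\mathcal B$ be a $\kappa$-algebra with a multiplicative
non-archimedean norm. Let $\psi:A\to\mathcal B$ be a $\kappa$-algebra
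homomorphism with $\|\psi(x)\|\le2$ and $\|\psi(y)\|\le2$. Then
$\|\psi(f)\|\le2^d$ for all $f\in A_d$.
\end{lemma}
\begin{proof}
Fix $\iota$, and let $\mu$ be the largest of the numbers $|\iota(u_i)|$ and
$|\iota(v_i)|$. If $\mu>1$, the relation for a variable attaining this
maximum gives $\mu^q\le2^q\mu^Q$. So $\mu\le2^{q/(q-Q)}\le4$. This proves 1).

For 2), let $T^N+a_1T^{N-1}+\dots+a_N\in S[T]$ be the characteristic
polynomial of multiplication by $f$ on $A$. It equals
$\prod_\iota(T-\iota(f))$, so $\deg a_i\le id$. Hence
$\|\psi(a_i)\|\le2^{id}$. By Cayley--Hamilton,
\[
\psi(f)^N+\psi(a_1)\psi(f)^{N-1}+\dots+\psi(a_N)=0.
\]
If $\|\psi(f)\|>2^d$, the first term has strictly larger norm than all the
others, which is impossible.
\end{proof}

The next proposition bounds the ramification at infinity. The point is that
the bound does not depend on $k$.

\begin{proposition}\label{slope}
We have $\partial_xA_d\subseteq A_{d+c}$ and
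$\partial_yA_d\subseteq A_{d+c}$ for all $d$.
\end{proposition}
\begin{proof}
The relations are symmetric under $(x,u)\leftrightarrow(y,v)$, so it
suffices to treat $\partial_x$. Fix $\iota$, and write $x,y,u,v$ also for
their images in $K$. Put
\[
\rho=2^{-Q-2},\qquad r=4^{-Q}\rho=2^{-c}.
\]
Let $\mathcal B$ be the ring of power series $\sum a_js^j$ over $K$ with
$|a_j|r^j\to0$. It is complete for the multiplicative norm
$\max_j|a_j|r^j$. On vectors we use the maximum norm.

We look for $\delta,\varepsilon\in(s\mathcal B)^k$ such that
$(x+s,\,y,\,u+\delta,\,v+\varepsilon)$ satisfies \eqref{relations}. As $\wp$
and the $Q$-th power map are additive, this is the equation
$\eta=\eta_0+\Psi(\eta)$ for $\eta=(\delta,\varepsilon)$, where
\begin{align*}
\eta_0&=\big(-\wp(s)Mv^{(Q)},\ 0\big),\\
\Psi(\delta,\varepsilon)&=\big(\delta^{(q)}-\wp(x+s)M\varepsilon^{(Q)},\
\varepsilon^{(q)}-\wp(y)M\delta^{(Q)}\big).
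\end{align*}
By Lemma \ref{poles} 1), we have $\|\eta_0\|\le r\cdot4^Q=\rho$. The map
$\Psi$ is additive and continuous. Since $2^q\rho^{Q-1}=2^{2-Q}$, for
$\|\eta\|\le\rho$ we have
\[
\|\Psi(\eta)\|\le\max\big(\|\eta\|^q,\ 2^q\|\eta\|^Q\big)
\le\tfrac12\|\eta\|.
\]
So $\eta=\sum_{j\ge0}\Psi^j(\eta_0)$ converges to a solution. All its
entries have constant term zero.

We obtain a $\kappa$-algebra homomorphism $\psi:A\to\mathcal B$ with
$\psi(x)=x+s$, $\psi(y)=y$, and $\psi\equiv\iota$ modulo $s$. The
coefficient of $s$ in $\psi$ is a derivation $A\to K$ sending $x$ to $1$ and
$y$ to $0$. It is thus $\iota\circ\partial_x$. For $f\in A_d$, Lemma
\ref{poles} 2) now gives
\[
|\iota(\partial_xf)|\cdot r\le\|\psi(f)\|\le2^d.
\]
This holds for every $\iota$, so $\partial_xf\in A_{d+c}$.
\end{proof}

\subsection{Derivatives and the Cartier operator on tables}

Two affine lines of the surface pass through each point of $\Sigma$. We
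will use them to differentiate.

\begin{construction}
For $\sigma=(x_0,y_0,u_0,v_0)\in\Sigma$, put
\begin{align*}
L_{x,\sigma}(s)&=(x_0+s,\ y_0,\ u_0+sMv_0^{(Q)},\ v_0),\\
L_{y,\sigma}(s)&=(x_0,\ y_0+s,\ u_0,\ v_0+sMu_0^{(Q)}).
\end{align*}
Both satisfy \eqref{relations} identically in $s$. For instance, for
$L_{x,\sigma}$ both sides of the first relation are $\wp(s)Mv_0^{(Q)}$, and
both sides of the second are zero. We define linear operators on tables by
\[
(D_x\tau)(\sigma)=-\sum_{s\in\kappa}s^{q-2}\tau(L_{x,\sigma}(s)),\qquad
(D_y\tau)(\sigma)=-\sum_{s\in\kappa}s^{q-2}\tau(L_{y,\sigma}(s)).
\]
\end{construction}

\begin{lemma}\label{lines}
For $f\in A_{q-1}$, we have $\ev(\partial_xf)=D_x\ev(f)$ and
$\ev(\partial_yf)=D_y\ev(f)$.
\end{lemma}
\begin{proof}
The line $L_{x,\sigma}$ defines a homomorphism $\psi:A\to\kappa[s]$. We
apply Lemma \ref{poles} 2) with the norm $2^{\deg}$ on $\kappa[s]$, and find
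that $\psi(f)$ has degree at most $q-1$. As in the previous proof, its
coefficient of $s$ is $(\partial_xf)(\sigma)$. For $0\le j\le q-1$, the sum
$\sum_{s\in\kappa}s^{q-2+j}$ is $-1$ if $j=1$, and is $0$ otherwise. This
gives the first formula, and the second is symmetric.
\end{proof}

As $A$ is \'etale over $S$, the elements $x^iy^j$ with $0\le i,j<p$ form a
basis of $A$ over its subring of $p$-th powers. Moreover $A$ is reduced. So
each $f\in A$ is uniquely of the form
\begin{equation}\label{expansion}
f=\sum_{0\le i,j<p}x^iy^jf_{ij}^{\,p},\qquad f_{ij}\in A.
\end{equation}
The Cartier operator is $\mathcal C(f)=f_{p-1,p-1}$. Since
$((p-1)!)^2=1$ in $\F_p$, we have
\[
\mathcal C(f)^p=\partial_x^{p-1}\partial_y^{p-1}f,\qquad\text{and also}
\qquad f_{ij}=\mathcal C(x^{p-1-i}y^{p-1-j}f).
\]
For a table $\tau$ we put
$\overline{\mathcal C}(\tau)=(D_x^{p-1}D_y^{p-1}\tau)^{1/p}$, where the root
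is taken entrywise in $\kappa$. Each entry of $\overline{\mathcal C}(\tau)$
depends on at most $q^{2(p-1)}$ entries of $\tau$.

\begin{lemma}\label{cartier}
Let $g\in A_{4p(p-1)}$ and $f\in A_d$ with $d\le4\beta$. Then
\[
\mathcal C(gf)\in A_{(d+\beta)/2},\qquad
\ev(\mathcal C(gf))=\overline{\mathcal C}\big(\ev(g)\ev(f)\big).
\]
\end{lemma}
\begin{proof}
We have $4p(p-1)+2(p-1)c=\beta$. By Proposition \ref{slope}, all derivatives
of $gf$ of order at most $2(p-1)$ lie in $A_{d+\beta}$. So
$\mathcal C(gf)\in A_{(d+\beta)/p}$, which gives the first claim. As
$d+\beta\le5\beta\le q-1$, Lemma \ref{lines} applies to each of these
derivatives. This gives the second claim.
\end{proof}

\begin{proposition}\label{injective}
The map $\ev$ is injective on $A_{4\beta}$.
\end{proposition}
\begin{proof}
Let $I\subseteq A$ be the ideal $\ker(\ev)$, and let $V=I\cap A_{4\beta}$.
If $f\in V$, then all $f_{ij}$ lie in $V$ by Lemma \ref{cartier}. By
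\eqref{expansion}, an inclusion $V\subseteq I^e$ therefore implies
$V\subseteq I^{pe}$. So $V\subseteq\bigcap_eI^e$. By Krull's intersection
theorem, an element $f\in V$ is zero in the local ring at each point of
$\Sigma$. The connected components of the smooth scheme $\Spec A$ are
integral, and each meets $\Sigma$ by Lemma \ref{basic}. Hence $f=0$.
\end{proof}

\subsection{Construction of the local multiplication}

\begin{construction}\label{reduction}
Let $\ell=\ell_{\xi^{1/p}}$, and put $X=x-\ell^p$ and $Y=y-\ell^p$. These
elements lie in $A_{2p}\cap\ker\varphi$. So $g=X^{p-1}Y^{p-1}$ lies in
$A_{4p(p-1)}$. We define additive operators on $A$ by
\[
R(f)=\mathcal C(gf),\qquad T=\theta\circ R^{28}.
\]
The automorphism $\theta$ permutes $\Sigma$. Let $\overline\theta$ be the
permutation of the entries of a table such that
$\ev\circ\,\theta=\overline\theta\circ\ev$. We define operators on tables by
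\[
\overline R(\tau)=\overline{\mathcal C}(\ev(g)\,\tau),\qquad
\overline T=\overline\theta\circ\overline R^{\,28}.
\]
We have $\overline R(a^p\tau)=a\overline R(\tau)$ for $a\in\kappa$, and
$p^{28}=q^2$. So $\overline T$ is $\kappa$-linear. Each row of its matrix
has at most $\Delta=q^{56(p-1)}$ non-zero entries.
\end{construction}

\begin{proposition}\label{contract}
For $f\in A_{4\beta}$, we have
\[
T(f)\in A_{2\beta},\qquad \ev(Tf)=\overline T\ev(f),\qquad
\varphi(Tf)=\varphi(f).
\]
\end{proposition}
\begin{proof}
By Lemma \ref{cartier}, we have $R(f)\in A_{5\beta/2}$, and
$R^j(f)\in A_{2\beta}$ for all $j\ge2$. The lemma thus applies at each of
the $28$ steps, and the first two claims follow.

Derivations kill $\ell^p$, so $\partial_xX=\partial_yY=1$ and
$\partial_yX=\partial_xY=0$. For any $f'\in A$, the Leibniz rule gives
\[
R(f')^p=\partial_x^{p-1}\partial_y^{p-1}(X^{p-1}Y^{p-1}f')
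\equiv((p-1)!)^2f'=f'\pmod{(X,Y)}.
\]
Hence $\varphi(Rf')^p=\varphi(f')$. By Lemma \ref{basic} 2), we get
$\varphi(Tf)=\varphi(R^{28}f)^{p^{28}}=\varphi(f)$.
\end{proof}

For two tables we put $\tau*\tau'=\overline T(\tau\tau')$, where $\tau\tau'$
is the entrywise product. Each entry of $\tau*\tau'$ depends on at most
$\Delta$ entries of each factor, and $\Delta$ depends only on $p$.

\begin{theorem}\label{localmult}
Let $F$ be a finite field containing $\F_{p^{28}}$. There are a subspace
$C\subseteq\kappa^\Sigma$ and $\kappa$-linear maps $\enc:F\to C$ and
$\dec:\kappa^\Sigma\to F$ with the following properties.

1) We have $\dec(\enc(a))=a$ for all $a\in F$.

2) For $\tau,\tau'\in C$, we have $\tau*\tau'\in C$ and
$\dec(\tau*\tau')=\dec(\tau)\dec(\tau')$.

3) The matrices of $\overline T$, $\enc$ and $\dec$ can be computed from a
defining polynomial of $F$ in deterministic time $|F|^{O(1)}$.
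\end{theorem}
\begin{proof}
Put $\enc(a)=\ev(\ell_a)$. Consider the bilinear operation
\[
\big((\tau,a),(\tau',a')\big)\mapsto(\tau*\tau',\,aa')
\]
on $\kappa^\Sigma\oplus F$. Let $W$ be the smallest subspace which is closed
under this operation and contains all pairs $(\enc(a),a)$.

The subspace $W'=\{(\ev(f),\varphi(f)):f\in A_{2\beta}\}$ contains these
pairs by Lemma \ref{poles} 1). It is closed under the operation, as one
sees by applying Proposition \ref{contract} to a product of two elements of
$A_{2\beta}$. So $W\subseteq W'$. By Proposition \ref{injective}, $W'$
projects injectively to $\kappa^\Sigma$. Hence $W$ is the graph of a linear
map from a subspace $C\subseteq\kappa^\Sigma$ to $F$. Let $\dec$ be a linear
extension of this map to $\kappa^\Sigma$. Then 1) and 2) hold.

For 3), recall that $|\Sigma|=q^2|F|^2$. An embedding of $\F_{q^2}$, a basis
$b$, and the matrices $M$ and $G$ are found by search in $F$ and linear
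algebra. The maps $\enc$ and $\overline T$ are then given by the explicit
formulas above. To find a basis of $W$, start with the pairs
$(\enc(b_i),b_i)$. As long as the product of two current basis vectors is
outside their span, adjoin it. This stops after at most $|\Sigma|+k$ steps,
and by bilinearity the final span is $W$. We then get $\dec$ by linear
algebra.
\end{proof}

\begin{remark}
It follows that a formula of height $h$ over $F$ can be evaluated in Boolean
depth $O(h+\log|F|)$. One encodes the constants, replaces $\times$ by $*$,
and decodes once at the root. With $|F|=n^{O(1)}$ and interpolation, this
already gives our upper bounds in non-uniform $\NC$. The purpose of the next
section is to make them uniform.
\end{remark}

\section{Evaluation of formulas in characteristic $p$}

\subsection{Reduction to small fields}

We first pass from polynomials to a finite field. We then shrink the field
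until the data of Theorem \ref{localmult} can be computed in small space.

\begin{lemma}\label{interpolate}
Let $\Phi_w$ be a uniform formula over $\F_p[t_1,\dots,t_r]$, and let
$j=(j_1,\dots,j_r)$ be a short tuple of exponents. There is a uniform
formula over a field of degree at least $2$ and at most $O(\log n)$ over
$\F_p$, whose value is the coefficient of $t_1^{j_1}\cdots t_r^{j_r}$ in the
value of $\Phi_w$.
\end{lemma}
\begin{proof}
Let $h$ be the height and $g$ the value of $\Phi_w$. Then $\deg g\le2^h$, so
we may assume that all $j_i\le2^h$. Let $F$ be defined by the first monic
irreducible polynomial of degree $h+2$. Then $|F|-1>2^h$. By orthogonality
of the characters of $F^\times$, the coefficient equals
\[
(-1)^r\sum_{a\in(F^\times)^r}g(a)\,a_1^{-j_1}\cdots a_r^{-j_r}.
\]
We write the sum as a complete tree of $+$ gates indexed by the binary codes
of $a$. Invalid codes get the constant $0$. Below each valid code we put a
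$\times$ gate. Its left subformula is $\Phi_w$ with $t_i$ replaced by $a_i$.
Its right subformula is a complete tree of $\times$ gates with one leaf
$(-1)^r$ and, for each $i$, a block of $2^h$ leaves of which the first $j_i$
are $a_i^{-1}$. All other leaves are $1$. The height is $O(\log n)$, and the
labels are easy by Lemma \ref{easy}.
\end{proof}

The next lemma is the polynomial version of one round of the recursion in
\cite{Jung}.

\begin{lemma}\label{shrink}
Let $\Phi_w$ be a uniform formula over $F=\F_p[t]/(m)$ whose value lies in
$\F_p$. Suppose $e=\deg m\ge2$, and put $B=\lceil\log_2e\rceil$. Then there
is a uniform formula with the same value over a field $F'$ of degree $28B$
over $\F_p$.
\end{lemma}
\begin{proof}
Define $F'$ by the first monic irreducible polynomial of degree $28B$. Then
$e2^B\le|F'|=e^{O(1)}$. We attach polynomials $g_\alpha,g'_\alpha\in\F_p[t]$
to the addresses of $\Phi_w$, from the leaves upwards. If $\lambda(\alpha)$
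is a constant, let $g_\alpha$ be its representative of degree less than $e$.
Otherwise, let $g_\alpha$ be the result of applying $\lambda(\alpha)$ to
$g'_{\alpha0}$ and $g'_{\alpha1}$. Let $g'_\alpha$ be the remainder of
$g_\alpha$ modulo $m$ if $B$ divides the length of $\alpha$, and let
$g'_\alpha=g_\alpha$ otherwise.

Both polynomials represent $\val(\alpha)$. A reduction occurs every $B$
levels, so their degrees are at most $(e-1)2^B<|F'|$. As the value of
$\Phi_w$ lies in $\F_p$, it equals $g'_\emptyset(0)$. If $B$ divides the
length of $\alpha$, Lagrange interpolation gives, for $z\in F'$,
\begin{equation}\label{lagrange}
g'_\alpha(z)=\sum_{z'\in F'}\gamma(z,z')\,g_\alpha(z').
\end{equation}
Here $\gamma(z,z')$ is the value at $z$ of the remainder modulo $m$ of
\[
1-(t-z')^{|F'|-1}=1-\sum_{i=0}^{|F'|-1}z'^{\,|F'|-1-i}\,t^i,
\qquad 0^0=1.
\]
The remainder of $t^i$ is a column of the $i$-th power of the companion
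matrix of $m$. An entry of this power is computed by recursive squaring in
space $O(\log^2e)$. So $\gamma(z,z')$ is computable from $m,z,z'$ in small
space.

We now expand $g'_\emptyset(0)$ into a formula over $F'$. We alternately use
\eqref{lagrange} and follow $B$ levels of $\Phi_w$, evaluated at the current
point $z'$. An address of the new formula is a sequence of groups. Each
group consists of the code of $z'$, one bit selecting a factor in
\eqref{lagrange}, and $B$ bits of an address of $\Phi_w$. A group has length
$O(B)$. If $\Phi_w$ has height $h$, the new height is thus
$O(h+B)=O(\log n)$.

From a new address we can extract, in small space, the old address $\alpha$,
the last two points $z,z'$, and the position in the current group. The new
label is $+$, $\times$, $0$ (for an invalid code), $\gamma(z,z')$, the
operation $\lambda(\alpha)$, or the value at $z'$ of the representative of
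the constant $\lambda(\alpha)$. By Lemma \ref{easy}, it is easy.
\end{proof}

\subsection{The evaluation theorem}

\begin{theorem}\label{main}
Let $\Phi_w$ be a uniform formula over $\F_p[t_1,\dots,t_r]$. The
coefficient of $t_1^{j_1}\cdots t_r^{j_r}$ in its value is an easy function
of $w$ and $(j_1,\dots,j_r)$. In particular, the set of $w$ for which the
value is zero belongs to $\ALT$.
\end{theorem}
\begin{proof}
The second statement follows from the first by quantifying over the
exponents, which are short. For the first, we apply Lemma \ref{interpolate},
and then Lemma \ref{shrink} twice. The coefficient becomes the value of a
uniform formula over a field $F$ whose degree over $\F_p$ is divisible by
$28$ and is $O(\log\log\log n)$. Let $\lambda$ be its label function. We
have $|F|=(\log\log n)^{O(1)}$. So the data of Theorem \ref{localmult} can be
computed in small space, and we always compute them by the same
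deterministic algorithm.

To each address we attach a table
\[
\tau_\alpha=\begin{cases}
\enc(\lambda(\alpha))&\text{if $\lambda(\alpha)$ is a constant},\\
\tau_{\alpha0}+\tau_{\alpha1}&\text{if }\lambda(\alpha)=+,\\
\tau_{\alpha0}*\tau_{\alpha1}&\text{if }\lambda(\alpha)=\times.
\end{cases}
\]
By Theorem \ref{localmult} and induction, we have $\tau_\alpha\in C$ and
$\dec(\tau_\alpha)=\val(\alpha)$. The value of the formula lies in $\F_p$.
Composing $\dec$ with a $\kappa$-linear retraction $F\to\kappa$, we get
constants $\pi_\sigma\in\kappa$ such that
\begin{equation}\label{top}
\val(\emptyset)=\sum_{\sigma\in\Sigma}\pi_\sigma\,\tau_\emptyset(\sigma).
\end{equation}

Fix a power of two $\Delta'>\Delta$. For each $\sigma\in\Sigma$, compute a
list $\sigma_0,\dots,\sigma_{\Delta'-1}$ of points of $\Sigma$ which starts
with $\sigma_0=\sigma$ and contains the support of the row $\sigma$ of
$\overline T$. If $\lambda(\alpha)$ is an operation $\circ$, then
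\begin{equation}\label{step}
\tau_\alpha(\sigma)=\sum_{i=0}^{\Delta'-1}c_i(\sigma,\circ)\,
\big(\tau_{\alpha0}(\sigma_i)\circ\tau_{\alpha1}(\sigma_i)\big).
\end{equation}
For $\circ=+$ the coefficients are $1,0,\dots,0$. For $\circ=\times$ they
are the entries of that row of $\overline T$, with $0$ at repeated points.
Note that the list does not depend on the label.

Expanding \eqref{top} by \eqref{step} gives a formula over the fixed field
$\kappa$. Its first $O(\log|\Sigma|)$ levels select a point of $\Sigma$.
After that, each level of the old formula is replaced by a group of
$\log_2\Delta'+2$ levels. These select an index $i$, one of the two factors
in \eqref{step}, and a child of $\alpha$. So the height is $O(\log n)$.

By scanning a new address and storing the current point of $\Sigma$, we can
compute in small space the old address $\alpha$, the point $\sigma$, and
the position in the current group. At the start of a group, the new label is
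$\enc(\lambda(\alpha))(\sigma)$ if $\lambda(\alpha)$ is a constant. All other
labels are read off from \eqref{top} and \eqref{step}. In every case the
label is computable in small space from the new address, the defining
polynomial of $F$, and the single label $\lambda(\alpha)$. Hence the new
formula is uniform, and its value is easy by Lemma \ref{fixedfield}.
\end{proof}

\begin{corollary}\label{matrices}
Fix $d$. The product of $n$ matrices of size $d\times d$ over $\F_p[t]$,
whose entries are given by their lists of $n$ coefficients, can be computed
in uniform $\NC$.
\end{corollary}
\begin{proof}
Pad the number of factors to a power of two by identity matrices. The
$(i,j)$ entry of the product over a dyadic interval is the sum over $l$ of
the $(i,l)$ entry for its left half times the $(l,j)$ entry for its right
half. This gives a formula of height $O(\log n)$ in the entries of the
factors. A finite automaton recovers the interval and the pair $(i,j)$ from
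an address. An entry $\sum_\nu a_\nu t^\nu$ of a factor is a sum tree of
product trees of height $O(\log n)$, whose constants are $t$, $0$, $1$ and
symbols of the input. So each entry of the product is the value of a uniform
formula, and Theorem \ref{main} applies.
\end{proof}

\section{Word problems}

\subsection{Linear groups in positive characteristic}

We will use the following lower bound, which is due to Robinson \cite{Rob}
for free groups and to Barrington \cite{Bar} for finite groups.

\begin{theorem}\label{hard}
The word problem of a finitely generated non-solvable linear group is
$\ALT$-hard.
\end{theorem}
\begin{proof}
This is contained in \cite{BFLW} Theorem 36.
\end{proof}

\begin{theorem}\label{linear}
Let $G$ be a finitely generated subgroup of $\mathrm{GL}_d(L)$, where $L$ is
a field of characteristic $p$. Then the word problem of $G$ is in $\ALT$. If
$G$ is not solvable, it is $\ALT$-complete.
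\end{theorem}
\begin{proof}
We may assume that $L$ is finitely generated. It is then a finite extension
of a field $\F_p(t_1,\dots,t_r)$. By restricting scalars and increasing $d$,
we may assume that it equals this field. Write each generator or inverse
generator $a$ as $P_a/D$, where $P_a$ is a matrix over $\F_p[t_1,\dots,t_r]$
and $D$ is a common denominator. A word $a_1\cdots a_n$ is trivial if and
only if
\[
P_{a_1}\cdots P_{a_n}-D^n\cdot\mathrm{Id}=0.
\]
The polynomial $D$ and the entries of the $P_a$ have fixed formulas. As in
the proof of Corollary \ref{matrices}, each of the $d^2$ entries on the left
is then the value of a uniform formula. The first statement follows from
Theorem \ref{main}, and the second from Theorem \ref{hard}.
\end{proof}

\subsection{Free groups and virtually special groups}

\begin{corollary}\label{free}
The word problem of a finitely generated non-abelian free group is
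$\ALT$-complete. In particular, it has Boolean formulas of polynomial size.
\end{corollary}
\begin{proof}
Consider the elements of order three
\[
U=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
V=\begin{pmatrix}1&0\\t&1\end{pmatrix}
\]
of $\mathrm{SL}_2(\F_3[t])$. Let $X_1$ be the set of column vectors $(f,g)$
over $\F_3[t]$ with $\deg f>\deg g$, and $X_2$ the set of those with
$\deg g>\deg f$. Then $U^{\pm1}X_2\subseteq X_1$ and
$V^{\pm1}X_1\subseteq X_2$. By the ping-pong lemma, $U$ and $V$ generate
$\Z/3*\Z/3$. The kernel of the map from this group to $\Z/3\times\Z/3$ is
free of rank four, so it contains free groups of every finite rank. Now
apply Theorem \ref{linear}.
\end{proof}

The \emph{power word problem} of a group asks whether
$w_1^{e_1}\cdots w_s^{e_s}=1$, where the $w_i$ are words and the $e_i$ are
integers written in binary. It contains the word problem as a special case.
A group is \emph{virtually special} if a subgroup of finite index embeds in
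a finitely generated right-angled Artin group. Examples are finitely
generated Coxeter groups \cite{HW} and fundamental groups of closed
hyperbolic $3$-manifolds \cite{Agol}.

\begin{corollary}\label{special}
The word problem and the power word problem of a finitely generated
virtually special group are in $\ALT$.
\end{corollary}
\begin{proof}
We use two results of Lohrey, Stober and Wei{\ss} \cite{LSW}. First, the
power word problem of a fixed right-angled Artin group is decided by uniform
$\mathsf{AC}^0$ circuits with oracle gates for the word problem of the free
group of rank two. Uniform $\NC$ is closed under such reductions, so this
problem is in $\ALT$ by Corollary \ref{free}. The bound passes to finitely
generated subgroups by substituting fixed words for their generators.
Second, the power word problem of a finitely generated group reduces to that
of any subgroup of finite index by a uniform $\NC$ many-one reduction. This
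gives the claim.
\end{proof}

\end{document}
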